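\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathrm P}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the Occurrence of Time-Periodic Bifurcation in the Flow of a Navier--Stokes Liquid past a Rotating Circular Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that time-periodic bifurcation takes place in the two-dimensional flow of a viscous liquid past a circular cylinder spinning at a constant, sufficiently large rate. The liquid fills the exterior of the cylinder, adheres to it, moves uniformly at infinity, and is subject to no body force. We make no spectral hypothesis and use no numerical computation. Let $\e$ be the ratio of the speed of the stream to that of the surface of the cylinder. For every small $\e$ we construct a branch of steady flows, at Reynolds numbers of order $1/\e$, and show that time-periodic flows bifurcate from it at no fewer than $c/\e$ distinct frequencies. The main step is to prove that the boundary layer, which is a Stokes oscillatory layer superposed on a uniform shear, has an unstable Floquet exponent. This is achieved by continuing the Floquet problem to negative wave numbers and applying the Phragm\'en--Lindel\"of principle.
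\end{abstract}

\section{Introduction}
A viscous liquid driven by time-independent data may respond with a time-periodic motion. The standard example is the stream past a circular cylinder, which is steady at small Reynolds number and oscillates beyond a critical one. If the cylinder spins about its axis, computations at moderate Reynolds number indicate that a fast enough rotation suppresses the oscillations \cite{MK}. The aim of this paper is to prove, from the Navier--Stokes equations alone, that self-oscillation nevertheless occurs for \emph{every} sufficiently large rate of rotation, at a Reynolds number proportional to that rate.

Take as units the radius $\ell$ of the cylinder and the constant speed $v_*$ of its surface. If $v_\infty$ is the speed of the stream and $\nu$ the kinematic viscosity, the two parameters are the speed ratio $\e:=v_\infty/v_*$ and the Reynolds number $\lambda:=v_\infty\ell/\nu$. In $\Omega:=\{x\in\R^2:|x|>1\}$ the equations read
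\begin{equation}\label{NS}
\begin{gathered}
\partial_tV+V\cdot\nabla V=\frac{\e}{\lambda}\,\Delta V-\nabla p,\qquad \Div V=0\qquad\text{in }\Omega\times\R,\\
V=e_\theta\ \text{ at }\partial\Omega\times\R,\qquad \lim_{|x|\to\infty}V(x,t)=\e e_1 .
\end{gathered}
\end{equation}
We keep $\e$ fixed and use $\lambda$ as bifurcation parameter.

The theorem of Hopf \cite{Ho} was carried over to flow in bounded regions by Iudovich \cite{Iu}, Joseph \& Sattinger \cite{JS} and Iooss \cite{Io}. In an exterior region the essential spectrum of the linearization reaches the origin. This difficulty was overcome in three dimensions by Babenko \cite{Ba} and Sazonov \cite{Sa}, and in two dimensions by Galdi \cite{Ga}, who places the time average of the flow and its oscillatory part in different spaces. His theorem gives bifurcation from a steady flow under three hypotheses: (H1) the steady linearized problem has only the trivial solution; (H2) there is a simple, non-resonant pair of purely imaginary eigenvalues; (H3) this pair crosses the imaginary axis transversally.

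All these results are \emph{conditional}. For forced flow in bounded or periodic regions, bifurcation and even chaos have been established with computer assistance \cite{AK,Ca}. For a uniform stream past a circular cylinder, rotating or not, we know of no proof that an eigenvalue of the plane problem ever reaches the imaginary axis.

Our main result, Theorem \ref{main}, is unconditional. It states that \emph{there are constants $0<a_1<a_2$ such that, for every sufficiently small $\e$, problem \eqref{NS} has a branch of steady solutions for $a_1/\e\le\lambda\le a_2/\e$, from which analytic families of non-stationary, time-periodic solutions bifurcate at no fewer than $c/\e$ distinct frequencies.} We verify (H1), and we replace (H2)--(H3) by a non-zero net crossing of eigenvalues, which we also verify. The oscillations found here originate in the boundary layer. The onset of vortex shedding behind a cylinder at rest is a different mechanism, and it is not covered by our theorem.

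To describe the approach, set
\begin{equation}\label{par}
\delta:=(\e/\lambda)^{1/2},\qquad R:=\e/\delta=(\e\lambda)^{1/2},
\end{equation}
and let $\delta\to0$ with $R$ of order one. According to the formal theory of Glauert \cite{Gl} and Moore \cite{Mo}, the steady flow is irrotational outside a layer of thickness $\delta$.\footnote{Rigorous results on related layers, for a liquid at rest at infinity or contained in a disk, are given in \cite{GHM,PZ,FGLT}.} A point of the wall sees the stream change direction once per revolution. The layer is therefore a Stokes oscillatory layer, with profile $RU$, where
\begin{equation}\label{U}
U(t,y):=2e^{-y/\sqrt2}\sin\big(t-y/\sqrt2\big)
\end{equation}
and the polar angle plays the role of the time $t$. Disturbances of wavelength $O(\delta)$ obey a time-periodic Orr--Sommerfeld equation for this profile plus a uniform shear.

The main difficulty is to show that this equation has an unstable Floquet exponent. Instability of the frozen profiles does not suffice, because a disturbance that grows during one part of the cycle may decay during the rest. In fact, for the Stokes layer without shear, Hall \cite{Ha} found only stable modes in the range he explored, and unstable ones were first computed by Blennerhassett \& Bassom \cite{BB}. We argue indirectly. The equation can be continued analytically in its wave number $\alpha$ to small \emph{negative} values. There the inviscid operator has a simple real eigenvalue that dominates the spectrum during the whole cycle, so the growth rate can be calculated. This eigenvalue exceeds $\max_yU$, on average, by an amount at least of order $|\alpha|^{2/3}$. If the physical problem were always stable, the Phragm\'en--Lindel\"of principle would force the excess to be $O(|\alpha|)$.\footnote{The subharmonicity of the logarithm of the spectral radius is due to Vesentini \cite{Ve}. The use of subharmonicity to bound growth rates from below goes back to Herman \cite{He}.}

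The paper is organized as follows. Section 2 collects notation and known results. In Section 3 we construct the steady flow and verify (H1); see Proposition \ref{steady}. Section 4 is devoted to the Floquet problem, whose instability is Proposition \ref{unstable}. In Section 5 we show that its exponents govern the high-frequency spectrum of the full linearized operator. The bifurcation theorem is stated and proved in Section 6.

\section{Notation and Known Results}
We use polar coordinates $(r,\theta)$, $\theta\in\T:=\R/2\pi\mathbb Z$, and write $v^\perp:=(-v_2,v_1)$, $\nabla^\perp:=(-\partial_2,\partial_1)$, $\curl v:=\partial_1v_2-\partial_2v_1$. The Helmholtz projection of $L^s$ onto its solenoidal subspace $H_s$ is denoted by $\PP$. We fix $q\in(1,6/5)$. As in \cite{Ga}, $X^{2,q}$ is the space of vector fields with finite norm
\[
\|v_2\|_{\frac{2q}{2-q}}+\|\nabla v_2\|_q+\|v\|_{\frac{3q}{3-2q}}+\|\nabla v\|_{\frac{3q}{3-q}}+\|\partial_1v\|_q+\|D^2v\|_q .
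\]
Its elements are bounded and tend to zero at infinity. We set
\[
\X:=\{v\in X^{2,q}:D^2v\in L^2\},\qquad \Y:=H_q\cap H_2,\qquad Z:=W^{2,2}\cap W_0^{1,2}\cap H_2 .
\]
The subspaces $X_0^{2,q}$ and $\X_0$ consist of solenoidal fields vanishing at $\partial\Omega$. By $\mathscr W$ and $\mathscr H$ we mean the fields with zero time average in $W^{1,2}(\T;H_2)\cap L^2(\T;Z)$ and in $L^2(\T;H_2)$, respectively. Spaces are complexified when spectra are discussed.

For solenoidal $V$ with $V-\e e_1\in X^{2,q}$, put
\[
L_Vv:=\PP\big(\delta^2\Delta v-V\cdot\nabla v-v\cdot\nabla V\big).
\]
We shall use the following facts.\footnote{Numbering in \cite{Ga} refers to the 2015 arXiv version. The stream there has the opposite direction, which is immaterial.}
\begin{itemize}
\item[(K1)] The Oseen operator $\partial_1-\Delta$ is an isomorphism from the solenoidal fields of $X^{2,q}(\R^2)$ onto $H_q(\R^2)$ \cite[Theorem VII.4.1]{GaB}.
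\item[(K2)] The operators $L_V:X_0^{2,q}\to H_q$ and $\omega\partial_\tau-L_V:\mathscr W\to\mathscr H$, $\omega>0$, are Fredholm of index $0$, and $L_V-L_{\e e_1}:Z\to H_2$ is compact \cite[Proposition 3.1, Lemmas 3.2 and 3.5]{Ga}.
\item[(K3)] The map $(v,w)\mapsto v\cdot\nabla w$ is bounded from $X^{2,q}\times X^{2,q}$ to $L^q$, and from $X^{2,q}\times\mathscr W$, $\mathscr W\times X^{2,q}$ and $\mathscr W\times\mathscr W$ to $L^2(\Omega\times\T)$. Its time average is bounded from $\mathscr W\times\mathscr W$ to $L^q\cap L^2$ \cite[Lemma 4.1]{Ga}.
\end{itemize}

The boundary-layer variable is $y:=\delta^{-1}\log r$, and we write
\[
\Delta_\delta:=\partial_y^2+\delta^2\partial_\theta^2,\qquad\{f,g\}:=f_yg_\theta-f_\theta g_y .
\]
A field $W=\nabla^\perp(\delta y+\delta^2\Phi)$ has vorticity $\varpi=r^{-2}\Delta_\delta\Phi$. It equals $e_\theta$ at $\partial\Omega$ if $\Phi=\Phi_y=0$ there, and its steady vorticity equation is
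\begin{equation}\label{vortW}
\varpi_\theta-\Delta_\delta\varpi+\delta\{\Phi,\varpi\}=0 .
\end{equation}
For a perturbation $v=\nabla^\perp(\delta\varphi)$ put $\zeta:=\delta\curl v=r^{-2}\Delta_\delta\varphi$. The equation $(\sigma-L_W)v=\PP f$ means that
\begin{equation}\label{lamb}
\sigma v-\delta^2\Delta v+\delta^{-1}\zeta\,W^\perp+\varpi\,v^\perp+\nabla p=f,
\end{equation}
and its curl is
\begin{equation}\label{vort}
r^2\sigma\zeta+\zeta_\theta-\Delta_\delta\zeta+\delta\{\Phi,\zeta\}+\delta\{\varphi,\varpi\}=\delta r^2\curl f=(rf\cdot e_\theta)_y-\delta(rf\cdot e_r)_\theta .
\end{equation}
A field $F$ with $r^3F\in L^2$ and $r^3\curl F\in L^2$ differs by a gradient from $-r^{-1}\big(\int_r^\infty r'\curl F\,dr'\big)e_\theta$. Hence
\begin{equation}\label{curlF}
\|\PP F\|_\Y\le C\|r^3\curl F\|_2 .
\end{equation}

On the half-line, $E$ is the Hilbert space with norm $[u]:=\|e^{y/4}u\|_{L^2(0,\infty)}$. For functions of $(\theta,y)$ the same symbol denotes the norm of $L^2(\T;E)$. For $\re\alpha>-1/4$ the operator
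\[
(J_\alpha g)(y):=\int_y^\infty e^{\alpha(y-y')}g(y')\,dy'
\]
satisfies $(\partial_y-\alpha)J_\alpha g=-g$ and $[J_\alpha g]\le(\re\alpha+1/4)^{-1}[g]$.

In Sections 3 and 5, $R$ ranges over a fixed compact subset of $(0,\infty)$ and $\delta$ is small. The letter $C$ denotes positive constants independent of $\delta$. We write $A\preceq B$ if $A\le\delta^{-n}B$ for all small $\delta$, with an exponent $n$ depending only on $q$.

\section{The Steady-State Flow}
We first construct an approximate solution of arbitrarily high order. It then suffices to invert the linearization with a loss of a \emph{fixed} power of $\delta$.

\begin{lemma}\label{approx}
For every $N$ there is a smooth $W=\nabla^\perp(\delta y+\delta^2\Phi)$, with $\Phi=\Phi_y=0$ at $y=0$ and with $W-\e e_1\in\X$ continuous in $(\delta,R)$, such that
\begin{gather}
|W|\le2,\qquad r|W-\e e_1|+|\nabla W|\le C,\qquad \|\PP(\delta^2\Delta W-W\cdot\nabla W)\|_\Y\le\delta^N,\label{W1}\\
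|\Phi_y|+|\Phi_\theta|\le C(1+y)r,\qquad|\varpi|+|\varpi_y|+|\varpi_\theta|\le Ce^{-2y/3}.\label{W2}
\end{gather}
Moreover, as $\delta\to0$, $\Phi_y-R\,(U(\theta,y)-2\sin\theta)\to0$ with all derivatives, uniformly for bounded $y$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the linear span of the functions $y^le^{in\theta-\beta y}$ with integers $l\ge0$, $n$, and $\re\beta\ge1/\sqrt2$. For real $b=\sum b_n(y)e^{in\theta}\in\mathcal A$ set
\[
\Phi:=b-\sum_nb_n(0)e^{in\theta-\delta|n|y}-b_0'(0)\,y-2R\,\delta^{-1}\sinh(\delta y)\sin\theta .
\]
Then $\varpi=e^{-2\delta y}\Delta_\delta b$, $W\to\e e_1$ at infinity, and $\Phi=0$ at $y=0$. The condition $\Phi_y=0$ at $y=0$ amounts to
\begin{equation}\label{slip}
b_n'(0)+\delta|n|b_n(0)=2R\,(\sin\theta)_n\qquad(n\ne0).
\end{equation}
Insert $b=\sum_j\delta^jb^j$ in \eqref{vortW} and \eqref{slip}, and expand in powers of $\delta$. At order $j$ we obtain $(\partial_\theta-\partial_y^2)b^j_{yy}=F^j$, where $F^0=0$ and $F^j\in\mathcal A$ is determined by $b^0,\dots,b^{j-1}$. The values $\partial_yb_n^j(0)$, $n\neq0$, are also prescribed. In each Fourier mode this is an ordinary differential equation with constant coefficients, so it has a solution in $\mathcal A$. For $n\ne0$ the boundary condition is met by adding a multiple of $e^{in\theta-\sqrt{in}\,y}$. In particular, $b_y^0=RU$.

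Truncate the series at order $N'$, and remove the defect $O(\delta^{N'+1})$ in \eqref{slip} by adding $ye^{-y}$ times a trigonometric polynomial. By Taylor's formula the error in \eqref{vortW} is $O(\delta^{N'+1}e^{-2y/3})$. For $N'$ large, the last bound in \eqref{W1} follows from \eqref{curlF} with $F=\delta^2\nabla^\perp\varpi-\varpi W^\perp$. The other statements are read off the formula for $\Phi$.
\end{proof}

The next lemma solves the linearized problem without regard to the wall. We extend $W$ to the unit disk by the rigid rotation $re_\theta$.

\begin{lemma}\label{outer}
For $f\in L^q\cap L^2(\R^2)$ there is a unique solenoidal $v\in\X(\R^2)$ such that $-\delta^2\Delta v+(\curl v)W^\perp-f$ is a gradient. It satisfies $\|v\|_\X\preceq\|f\|_{L^q\cap L^2}$.
\end{lemma}

\begin{proof}
Put $B:=W-\e e_1$ and $\xi:=\curl v$, and consider
\[
\e\partial_1v-\delta^2\Delta v+t\,\PP(\xi B^\perp)=\PP f,\qquad 0\le t\le1 .
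\]
The case $t=1$ is the stated problem. Taking the curl and testing with $\xi\in W^{1,2}$ gives $\delta^2\|\nabla\xi\|_2\le\|f\|_2$. By \eqref{W1}, $B$ is bounded in $L^s$ for each $s\in(2,\infty]$. With $s_0:=3q/(3-q)<2$, the H\"older and Gagliardo--Nirenberg inequalities give
\[
\|\xi B\|_{L^q\cap L^2}\le C\|\xi\|_2\le C\|\xi\|_{s_0}^{s_0/2}\|\nabla\xi\|_2^{1-s_0/2}\preceq\|v\|_\X^{s_0/2}\|f\|_2^{1-s_0/2}.
\]
By (K1), rescaled, and Plancherel's theorem, $\|v\|_\X\preceq\|f\|_{L^q\cap L^2}+\|\xi B\|_{L^q\cap L^2}$. Young's inequality yields the estimate uniformly in $t$. Existence follows by the method of continuity.
\end{proof}

We now treat forces concentrated in the layer. The unknown $u$ below is the one underlying Ukai's formula for the half-space Stokes problem \cite{Uk}.

\begin{lemma}\label{inner}
Let $Y:=\delta^{-1/4}$. If $e^{y/3}f\in L^2(\Omega)$, there is $v\in\X_0$, depending linearly on $f$, such that
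\[
\|v\|_\X+e^{Y/5}\|L_Wv+\PP f\|_\Y\preceq\|e^{y/3}f\|_2 .
\]
\end{lemma}

\begin{proof}
Put $\xi:=\Delta_\delta\varphi=r^2\zeta$. Multiplied by $r^2$, equation \eqref{vort} with $\sigma=0$ becomes
\[
\xi_\theta-\Delta_\delta\xi+\mathcal P\varphi=g^0:=\delta r^4\curl f,
\]
where $\mathcal P\varphi:=4\delta\xi_y-4\delta^2\xi+\delta\{\Phi,\xi\}+2\delta^2\Phi_\theta\xi+\delta r^2\{\varphi,\varpi\}$. Here $g^0=h^0+h^1_y+\delta h^2_\theta$ with $[h^j]\preceq\|e^{y/3}f\|_2$. By \eqref{W2},
\begin{equation}\label{Pphi}
|\mathcal P\varphi|\le C\delta(1+y)r\,\mathcal N(\varphi),\qquad\mathcal N(\varphi):=|\xi|+|\xi_y|+|\xi_\theta|+e^{-y/2}(|\varphi_y|+|\varphi_\theta|).
\end{equation}

We define a solution $\varphi=\mathcal Sg$ of $\xi_\theta-\Delta_\delta\xi=g$, with $\varphi=\varphi_y=0$ at $y=0$, one Fourier mode at a time. Let $a:=\delta|n|$ and $G_n:=-J_ag_n$. For $n\ne0$ put $\beta:=\sqrt{in+a^2}$ and solve
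\[
-u_n''+\beta^2u_n=G_n,\qquad \varphi_n'+a\varphi_n=u_n,\qquad u_n(0)=\varphi_n(0)=0,\qquad u_n\in E .
\]
Then $\xi_n=u_n'-au_n$ solves the required equation. Since $\re\beta\ge|\beta|/\sqrt2\ge1/\sqrt2$, the explicit Green function gives
\[
|\beta|^2[u_n]+|\beta|\,[\xi_n]+[\xi_n']\le C[G_n],\qquad\sup|\varphi_n|\le C[u_n].
\]
For $n=0$ take $\xi_0=J_0G_0$, and integrate twice from $y=0$ to get $\varphi_0$. Then $[\xi_0]+[\xi_0']+\sup|\varphi_0'|\le C[G_0]$.

Now $|n|/|\beta|\le\min\{|n|^{1/2},\delta^{-1}\}$ and $[G_n]\le C[g_n]/(1+\delta|n|)$. For $g=g^0$ an integration by parts gives $[G_n]\le C\sum_j[h_n^j]$. Therefore
\[
[\mathcal N(\mathcal Sg)]\le C\delta^{-1/2}[g],\qquad[\mathcal N(\mathcal Sg^0)]\preceq\|e^{y/3}f\|_2 .
\]
By \eqref{Pphi}, the map $g\mapsto1_{y<Y}\mathcal P\mathcal Sg$ has norm at most $C\delta^{1/4}$ in $L^2(\T;E)$. We can thus solve $g=-1_{y<Y}\mathcal P\mathcal S(g^0+g)$, and $\varphi:=\mathcal S(g^0+g)$ satisfies $[\mathcal N(\varphi)]\preceq\|e^{y/3}f\|_2$.

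The field $v=\nabla^\perp(\delta\varphi)$ vanishes at $\partial\Omega$ and at infinity. As $e^{y/4}=r^{1/(4\delta)}$, we have $\|r^5\curl v\|_{W^{1,2}}\preceq[\mathcal N(\varphi)]$. The Biot--Savart law and elliptic regularity up to $\partial\Omega$ give the bound for $\|v\|_\X$. Finally, $F:=-\delta\nabla^\perp\zeta+\delta^{-1}\zeta W^\perp+\varpi v^\perp-f$ satisfies $\PP F=-L_Wv-\PP f$ and $\delta r^4\curl F=1_{y>Y}\mathcal P\varphi$. The remaining bound follows from \eqref{curlF} and \eqref{Pphi}.
\end{proof}

\begin{proposition}\label{steady}
For small $\delta$, problem \eqref{NS} has a steady solution $V$ with $\|V-W\|_\X\le\delta^2$, where $W$ is given by Lemma \ref{approx} for a fixed large $N$. The operator $L_V:X_0^{2,q}\to H_q$ is an isomorphism. For fixed $\e$, the map $\lambda\mapsto V-\e e_1\in\X$ is analytic.
\end{proposition}

\begin{proof}
Extend $f\in\Y$ by zero, and let $\nabla^\perp\psi$, $\psi(0)=0$, be the field given by Lemma \ref{outer}. Let $\chi(y)$ be smooth, zero near $y=0$ and one for $y\ge1$. Then $v^1:=\nabla^\perp(\chi\psi)\in\X_0$ satisfies $-L_Wv^1=f-\PP f^1$, where $f^1$ is the sum of $-\varpi(v^1)^\perp$ and of terms supported in $y\le1$. Consequently $\|v^1\|_\X+\|e^{y/3}f^1\|_2\preceq\|f\|_\Y$. Let $v^2$ correspond to $f^1$ by Lemma \ref{inner}. Then
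\[
\|L_W(v^1+v^2)+f\|_\Y\preceq e^{-Y/5}\|f\|_\Y .
\]
A Neumann series gives a right inverse of $L_W:\X_0\to\Y$ of norm at most $\delta^{-N_0}$, with $N_0$ \emph{independent of $N$}. Since $\Y$ is dense in $H_q$, (K2) shows that $L_W:X_0^{2,q}\to H_q$ is onto, hence injective. The right inverse is therefore an inverse.

Choose $N=2N_0+3$. The equation for $z=V-W$ is
\[
L_Wz=\PP(z\cdot\nabla z)-\PP(\delta^2\Delta W-W\cdot\nabla W).
\]
By (K3) and $\|z\cdot\nabla z'\|_2\le\|z\|_\infty\|\nabla z'\|_2$, the quadratic term is bounded from $\X\times\X$ to $\Y$. The contraction principle gives a solution with $\|z\|_\X\le2\delta^{N_0+3}$, unique in the ball of radius $\delta^{N_0+2}$. Moreover $L_V:\X_0\to\Y$ is an isomorphism, and by (K2) so is $L_V:X_0^{2,q}\to H_q$. Analyticity follows from the implicit function theorem and this uniqueness.
\end{proof}

\section{Analysis of the Boundary-Layer Operator}
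In this section we study the equation
\begin{equation}\label{OS}
\zeta_t=(\partial_y^2-\alpha^2)\zeta+2i\alpha y\,\zeta+\kappa\,(U\zeta-U''\varphi),\qquad\zeta=(\partial_y^2-\alpha^2)\varphi,
\end{equation}
for $y>0$, with $\varphi=\varphi'=0$ at $y=0$. Primes denote $y$-derivatives. The \emph{physical} values of the parameters are $\alpha>0$ and $\kappa=-ik$, $k>0$. In terms of $u:=\varphi'+\alpha\varphi$ we have $\zeta=u'-\alpha u$ and $\varphi=\int_0^ye^{-\alpha(y-y')}u\,dy'$. Equation \eqref{OS} results from applying $\partial_y-\alpha$ to
\begin{equation}\label{ueq}
u_t=A_\alpha u+\kappa B_\alpha(t)u,\qquad u|_{y=0}=0,
\end{equation}
where
\[
A_\alpha:=\partial_y^2-\alpha^2+2i\alpha(y+J_\alpha),\qquad B_\alpha:=U+K_\alpha,\qquad K_\alpha u:=J_\alpha(U'u+U''\varphi).
\]
Let $\M(\alpha,\kappa):u(0)\mapsto u(2\pi)$ be the period map of \eqref{ueq}. We first consider it on $L^2(0,\infty)$, for physical parameters.

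\begin{lemma}\label{basic}
Let $\alpha,k>0$ and $\M=\M(\alpha,-ik)$.
\begin{itemize}
\item[\rm(a)] The essential spectral radius of $\M$ is at most $e^{-2\pi\alpha^2}$.
\item[\rm(b)] After the change of variable $y\mapsto\alpha y$, $\M$ is analytic in $(\alpha,k)$.
\item[\rm(c)] There is $C$ such that $\|\M\|<1$ whenever $\alpha^2>C(1+k/\alpha)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On the whole line, $A_\alpha=(\partial_y-\alpha)^{-1}(\partial_y^2-\alpha^2+2i\alpha y)(\partial_y-\alpha)$. By Fourier transform, its semigroup has norm at most $(1+2t)e^{-\alpha^2t}$. Let $u_n$ solve \eqref{ueq} with unit initial data tending weakly to zero. Locally in time, $u_n$ is bounded in $L^2(W_0^{1,2})$, and it tends to zero in $L^2(L^2(0,Y))$ for each $Y$ by the Aubin--Lions lemma.

Take $\chi$ as in the previous proof. The operators $K_\alpha$ and $\chi J_\alpha-J_\alpha\chi$ are Hilbert--Schmidt, and $U$ decays. Hence $\chi u_n$ solves the whole-line equation $u_t=A_\alpha u$, and $(1-\chi)u_n$ the heat equation, with sources tending to zero in $L^2(W^{-1,2})$. Thus $\limsup_n\|u_n(t)\|_2\le(1+2t)e^{-\alpha^2t}$ for $t>0$. With $t=2\pi j$ this bounds the essential norm of $\M^j$, and (a) follows.

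(b) In the new variable the generator is $\alpha^2\partial_y^2+2iy$ plus a bounded operator, which is holomorphic in $(\alpha,k)$ near the positive axes. If $y$ is replaced by $\min\{y,n\}$, the first part generates contractions that are holomorphic in $\alpha$ for $\re\alpha^2>0$. They converge strongly for real $\alpha$ as $n\to\infty$. Vitali's theorem and the Duhamel series give (b).

(c) For $\alpha\ge1$ we have $\|J_\alpha\|\le1/\alpha$ and $\|K_\alpha\|\le C/\alpha$ in $L^2$. Therefore $\frac12\frac d{dt}\|u\|_2^2\le(-\alpha^2+2+Ck/\alpha)\|u\|_2^2$.
\end{proof}

We define the set of \emph{Floquet exponents}
\[
\Sigma(\alpha,k):=\{s\in\mathbb C:\ \re s>-\alpha^2,\ e^{2\pi s}\text{ is in the spectrum of }\M(\alpha,-ik)\}.
\]
By Lemma \ref{basic} it is discrete, and the corresponding $e^{2\pi s}$ are eigenvalues of finite multiplicity.

We now leave the physical range and work in $E$. For complex $|\alpha|\le1/20$, the operator $K_\alpha(t)$ is Hilbert--Schmidt in $E$, holomorphic in $\alpha$ and continuous in $t$. Put
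\[
\mu(t):=\max_{y\ge0}U(t,y)\ \ge\ \mu_0:=2e^{-2\pi}.
\]

\begin{lemma}\label{ray}
For all small $a>0$ and all $t$, the operator $B_{-a}(t)$ has in $E$ a real, algebraically simple eigenvalue $c(t,a)$. The rest of its spectrum is a compact subset of $\{\re c<c(t,a)\}$. Moreover,
\[
0<c(t,a)-\mu(t)\le Ca^{1/2}\ \text{ for all }t,\qquad c(t,a)-\mu(t)\ge a^{2/3}/C\ \text{ for }t\in[\pi,2\pi].
\]
\end{lemma}

\begin{proof}
Since $K_{-a}$ is compact, the spectrum in $\re c>\mu$ consists of isolated eigenvalues, and these satisfy $|c|\le C$. Applying $\partial_y+a$ to $B_{-a}u=cu$ gives the equivalent Rayleigh problem
\[
(U-c)(\varphi''-a^2\varphi)=U''\varphi,\qquad\varphi(0)=0,\qquad\varphi'-a\varphi\in E .
\]
Write $w:=c-U$ and $\varphi=we^{ay}\eta$. Up to a constant factor, the equation and the condition at infinity are equivalent to
\begin{equation}\label{jost}
w^2\eta'=h,\qquad h(y):=a\int_y^\infty e^{2a(y'-y)}(w^2)'\eta\,dy',\qquad\eta(\infty)=1 .
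\end{equation}
This Volterra problem has a unique bounded solution, holomorphic in $c$. The eigenvalues are thus the zeros of $\mathcal D(c):=\eta(0)$, and they are geometrically simple. A generalized eigenfunction would differ from $\partial_c\varphi$ by a multiple of $\varphi$, which forces $\mathcal D'(c)=0$. So simple zeros give algebraically simple eigenvalues.

\emph{Expansion of $\mathcal D$.}\footnote{This is a long-wave expansion of the classical type; cf.\ \cite{DH}.} Assume that
\begin{equation}\label{aI}
a\int_0^\infty e^{-y/2}|w|^{-2}dy\le C .
\end{equation}
Since $|(w^2)'|\le Ce^{-y/\sqrt2}$, Gronwall's lemma gives $|\eta|\le C$ and $|h|\le Cae^{-y/\sqrt2}$. Hence $\int|\eta-1|\le\int y|\eta'|\le C$. Replacing the exponential in \eqref{jost} by $1$ and integrating by parts, we get $h=a(c^2-w^2\eta)+O(a^2e^{-y/2})$. Division by $w^2$ and integration yield
\[
1-\eta(0)=a\int_0^\infty(c^2w^{-2}-1)\,dy+O(a).
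\]
The set $\{U\le\mu_0/2\}$ contributes $O(1)$ to the integral. Therefore
\begin{equation}\label{disp}
\mathcal D=1-a\mathcal F+a\mathcal E,\qquad\mathcal F(c):=\int_{U>\mu_0/2}\Big(1+\frac U{c-U}\Big)^2dy,\qquad|\mathcal E|\le C .
\end{equation}

\emph{Location of the zeros.} For small $x>0$ the set $S_x:=\{y:\mu-U\le x\}$ has measure at least $x/C$. If $t\in[\pi,2\pi]$, then $U(t,0)\le0$ and the maximum is interior, so the measure is at least $\sqrt x/C$. The function $\mathcal F(\mu+x)$ thus decreases from $+\infty$, and it is at most $C(1+x^{-2})$. Define $x$ by $a\mathcal F(\mu+x)=1$. Then $x\le Ca^{1/2}$, and $x\ge a^{2/3}/C$ for $t\in[\pi,2\pi]$. Condition \eqref{aI} holds for $\re c\ge\mu+x/2$, because there $|w|\ge(\mu+x-U)/2$.

In the disk $|c-\mu-x|\le x/8$, Cauchy's estimate gives $|\mathcal E'|\le C/x$. In the same disk $|\arg w|\le\arcsin\frac18$ and $\arg c$ is small, so
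\[
-\re\mathcal F'(c)=\re\int_{U>\mu_0/2}\frac{2cU}{w^3}\,dy\ge\frac{|S_x|}{Cx^3}\ge\frac1{Cx^2}.
\]
Hence $\re\mathcal D'\ge a/(Cx^2)$, and $\mathcal D$ is injective in the disk. It is real on the real axis, and $|\mathcal D(\mu+x)|\le Ca$. So it has exactly one zero $c_*$ in the disk, real and simple, with $c_*=\mu+x+O(x^2)$.

Now let $\re c\ge c_*$, with $c$ outside the disk. Then $|c-U|^2\ge(c_*-U)^2+(x/9)^2$. The modulus of the integrand of $\mathcal F(c)$ is thus at most its value at $c_*$, and on $S_x$ it is smaller by at least $1/(Cx^2)$. Hence $|\mathcal F(c)|\le\mathcal F(c_*)-1/(Cx)$. By \eqref{disp}, $|\mathcal D(c)|\ge a/(Cx)-Ca>0$. The lemma follows with $c(t,a):=c_*$.
\end{proof}

The next lemma is an adiabatic theorem. Its treatment of the viscous term is the compactness argument familiar from, e.g., \cite{ABC}.

\begin{lemma}\label{adia}
Let $A$ generate a $C_0$-semigroup on a Hilbert space, with $\|e^{tA}\|\le e^{Ct}$. Let $B=D+K$, where $D(t)$ and $K(t)$ are bounded, norm continuous and $2\pi$-periodic, and $K(t)$ is compact. Suppose $B(t)$ has an algebraically simple eigenvalue $b(t)$ such that, for some $\gamma>0$, the rest of its spectrum and the numerical range of $D(t)$ have real part at most $\re b(t)-\gamma$. Then the spectral radius $\rho_\Lambda$ of the period map of $u_t=Au+\Lambda B(t)u$ satisfies
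\[
\lim_{\Lambda\to\infty}\Lambda^{-1}\log\rho_\Lambda=\int_0^{2\pi}\re b(t)\,dt .
\]
\end{lemma}

\begin{proof}
The eigenvalue $b$ and its spectral projection $\Pi$ are continuous in $t$, and $e^{T(B-b)}=\Pi+O(e^{-\gamma T/2})$ uniformly in $t$. As $\Lambda\to\infty$, the operators $e^{\tau(A/\Lambda+D)}$ and their adjoints converge strongly to $e^{\tau D}$ and its adjoint. Since $K$ is compact, the Duhamel series in $K$ shows that
\[
e^{\tau(A/\Lambda+B)}-e^{\tau(A/\Lambda+D)}\to e^{\tau B}-e^{\tau D}
\]
\emph{in norm}, uniformly in $t$ and for bounded $\tau$.

Given a small $\eta>0$, fix $T$ large. Divide the period into $n=\lfloor2\pi\Lambda/T\rfloor$ equal intervals $[t_j,t_{j+1}]$, so that $T_\Lambda:=2\pi\Lambda/n\to T$. Freezing $B$ at $t_j$ changes the propagator over such an interval by $o(1)$. For large $\Lambda$ this propagator is therefore $e^{T_\Lambda b(t_j)}(\Pi_j+E_j)$, where $\Pi_j:=\Pi(t_j)$ and $\|E_j\|+\|\Pi_{j+1}-\Pi_j\|\le\eta$.

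If $\eta$ is small, $\Pi_j+E_j$ has norm at most $2$ from the norm $\|\Pi_ju\|+\|u-\Pi_ju\|$ to the next such norm. It also maps the cone $\|u-\Pi_ju\|\le\|\Pi_ju\|$ into the next cone, with $\|\Pi_{j+1}(\Pi_j+E_j)u\|\ge\frac12\|\Pi_ju\|$. Iterating over arbitrarily many periods, we find
\[
\Big|\log\rho_\Lambda-T_\Lambda\sum_{j=0}^{n-1}\re b(t_j)\Big|\le n\log2 .
\]
Divide by $\Lambda$, let $\Lambda\to\infty$, and then let $T\to\infty$.
\end{proof}

We can now prove the central result of this section.

\begin{proposition}\label{unstable}
There are $\alpha,k>0$ such that $\Sigma(\alpha,k)$ contains a point with positive real part.
\end{proposition}

\begin{proof}
Fix $z_0$ large and let $Q:=\{|z|>z_0,\ 0<\arg z<\pi/2\}$. For $z\in\overline Q$ and $\Lambda\ge1$ set
\[
\alpha=-z^{-2},\qquad\kappa=\Lambda z .
\]
On the imaginary side of $Q$, $\alpha$ is positive and $\kappa$ imaginary. On the real side, $\alpha<0<\kappa$.

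Throughout $\overline Q$ we have $\re(2i\alpha y)\le0$. By the Feynman--Kac formula, the Dirichlet semigroup of $\partial_y^2+2i\alpha y$ is dominated by the heat semigroup, so it has norm at most $e^{t/16}$ in $E$. The same formula shows that it is holomorphic for $z\in Q$ and strongly continuous on $\overline Q$. The other terms in \eqref{ueq} are bounded. Hence $\M(z):=\M(-z^{-2},\Lambda z)$ has the same regularity in $E$, and $\|\M(z)\|\le e^{C\Lambda|z|}$. With $\rho$ the spectral radius in $E$, put
\[
F_\Lambda(z):=\frac1{2\pi\Lambda}\log\rho(\M(z))\le C|z| .
\]
For $u\in E$, the function $\log[\M(z)^nu]$ is subharmonic and grows at most linearly. In the quadrant $Q$ it is therefore majorized by its Poisson integral. Take the supremum over $[u]=1$, divide by $n$, and let $n\to\infty$. Fatou's lemma gives
\begin{equation}\label{poisson}
F_\Lambda(z)\le\int_{\partial Q}F_\Lambda\,d\mathfrak m_z,\qquad z\in Q,
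\end{equation}
where $\mathfrak m_z$ is harmonic measure.

Suppose the proposition is false. On the imaginary side, $\M(z)$ is a compact perturbation of the period map of $A_\alpha+\kappa U$. The latter has norm at most $e^C$, since $\kappa U$ is skew-adjoint. An eigenvalue in $E$ is also one in $L^2$, and the sign of $\kappa$ is immaterial because $U(t+\pi,\cdot)=-U(t,\cdot)$. Consequently
\begin{equation}\label{imag}
F_\Lambda\le C/\Lambda\quad\text{on the imaginary side of }Q .
\end{equation}

Next denote time averages by a bar, and for real $x\ge z_0$ put
\[
g(x):=x\,\big(\bar c(x^{-2})-\bar\mu\big).
\]
By Lemma \ref{ray},
\begin{equation}\label{g}
x^{-1/3}/C\le g(x)\le C .
\end{equation}
The eigenvalue $c(t,a)$ is simple and strictly dominant, and this persists under small complex perturbations, uniformly in $t$. Thus $g$ extends holomorphically to a neighborhood of $[z_0,\infty)$. For $z\in\overline Q$ in a possibly smaller neighborhood, Lemma \ref{adia} applies to $A=A_\alpha$, $D=zU$, $K=zK_\alpha$, and gives
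\begin{equation}\label{real}
\lim_{\Lambda\to\infty}F_\Lambda(z)=\bar\mu\re z+\re g(z).
\end{equation}

Let $h$ be the bounded harmonic function in $Q$ equal to $g$ on the real side, to $0$ on the imaginary side, and to a large constant on the arc. The function $\re z$ is its own Poisson integral. Hence \eqref{poisson}, \eqref{imag}, \eqref{real} and Fatou's lemma give
\[
\limsup_{\Lambda\to\infty}F_\Lambda(z)\le\bar\mu\re z+h(z),\qquad z\in Q .
\]
By \eqref{real} again, $h\ge\re g$ near the real side, with equality on it.

Extend $h$ evenly across that side. Since $g$ is real on the real axis, $\re g$ is even too. The extended $h$ thus lies above a harmonic function that touches it at each real $x>z_0$, and so it has the sub-mean value property there. Hence $h$ is bounded and subharmonic in $\{|z|>z_0,\ \re z>0\}$, and it vanishes on the imaginary axis. By the Phragm\'en--Lindel\"of principle it is bounded by a multiple of the harmonic measure of the semicircle. This gives $g(x)=h(x)\le C/x$, which contradicts \eqref{g} as $x\to\infty$.
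\end{proof}

It remains to select a point where stability is lost and the higher harmonics are harmless. The following observation excludes eigenvalues that stay on the imaginary axis.

\begin{lemma}\label{res}
Let $p(s,\alpha)$ be a monic polynomial in $s$ whose coefficients are analytic on a compact interval $I$. Suppose that for one $\alpha\in I$ all its roots have negative real part. Then $p$ has a purely imaginary root for only finitely many $\alpha\in I$.
\end{lemma}

\begin{proof}
The resultant of $p(s,\alpha)$ and $\overline{p(-\bar s,\alpha)}$ is analytic on $I$. It vanishes whenever $p$ has a purely imaginary root, and it is non-zero at the given $\alpha$.
\end{proof}

\begin{proposition}\label{select}
There are $\alpha_0,k_0>0$ and $s_0\in i\R$ with the following property. For every integer $J\ge1$ there exist compact intervals $I\subset[\alpha_0/2,2\alpha_0]$ and $\mathcal K\subset[k_0/2,2k_0]$ of positive length, points $\alpha_s,\alpha_u\in I$, and a closed disk $D$ with center $s_0$ and radius less than $\min\{1/2,\alpha_0^2/32\}$, such that for $k\in\mathcal K$ and $1\le j\le J$:
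\begin{itemize}
\item[\rm(i)] $\Sigma(j\alpha,jk)$ does not meet $j\,\partial D$ for any $\alpha\in I$;
\item[\rm(ii)] $\Sigma(j\alpha_s,jk)\subset\{\re s<0\}$;
\item[\rm(iii)] $\Sigma(\alpha_u,k)\cap D$ contains a point with positive real part.
\end{itemize}
\end{proposition}

\begin{proof}
Let $k$ be as in Proposition \ref{unstable}. Let $\mathcal U$ be the set of $\alpha>0$ such that $\Sigma(j\alpha,jk)$ meets $\{\re s\ge0\}$ for some $j\ge1$. By Lemma \ref{basic}, $\mathcal U$ contains an interval and is bounded above, and locally in $\alpha$ only finitely many $j$ can occur. Let $\alpha_0$ be the largest accumulation point of $\mathcal U$. There are then points outside $\mathcal U$ arbitrarily close to $\alpha_0$.

There are also distinct $\alpha_n\to\alpha_0$, a fixed $j$, and $s_n\in\Sigma(j\alpha_n,jk)$ with $\re s_n\ge0$. As $\Sigma$ is $i$-periodic, we may assume $s_n\to s_0$. We have $\re s_0=0$, since otherwise a whole neighborhood of $\alpha_0$ would lie in $\mathcal U$. Rename $j\alpha_0$, $j\alpha_n$, $jk$ as $\alpha_0$, $\alpha_n$, $k_0$.

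By discreteness we can choose a small $D$, and then a small neighborhood $I$ of $\alpha_0$, so that (i) holds for $k=k_0$. This $I$ contains a point $\alpha_s$ satisfying (ii). For $\alpha\in I$, the points of $\Sigma(\alpha,k_0)\cap D$ are the roots of a monic polynomial with analytic coefficients. By Lemma \ref{res}, $\re s_n>0$ for large $n$, which gives (iii). All three properties persist for $k$ near $k_0$.
\end{proof}

\section{The Spectrum of the Linearized Operator}
We now regard $L_V$, with $V$ from Proposition \ref{steady}, as an operator in $H_2$ with domain $Z$. In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\Omega)$ with the measure $\delta^{-1}dx=r^2\,d\theta\,dy$.

\begin{lemma}\label{spec}
In the region $\re\sigma>-(\im\sigma)^2/R^2$, the spectrum of $L_V$ consists of isolated eigenvalues of finite multiplicity. The eigenvalues with $\re\sigma\ge0$ satisfy $|\sigma|\le C/\delta$.
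\end{lemma}

\begin{proof}
By Sobolev embedding,
\begin{equation}\label{VW}
\|(L_V-L_W)v\|\le C\delta^2(\|v\|+\|\nabla v\|).
\end{equation}
Testing $(\sigma-L_V)v=\PP f$ with $v$ therefore gives
\begin{equation}\label{energy}
\begin{aligned}
\re\sigma\,\|v\|^2+\tfrac12\delta^2\|\nabla v\|^2&\le C\|v\|(\|v\|+\|f\|),\\
|\im\sigma|\,\|v\|&\le C(\|\nabla v\|+\|v\|+\|f\|).
\end{aligned}
\end{equation}
This proves the second claim. The stated region is connected and does not meet the closure of the numerical range of the Oseen operator $L_{\e e_1}$, so it lies in the resolvent set of the latter. The first claim follows from (K2) and the analytic Fredholm theorem.
\end{proof}

\begin{proposition}\label{conv}
Consider a sequence of parameters, and of integers $m$, such that $\delta\to0$, $m\delta\to\alpha>0$ and $m\e\to k>0$.
\begin{itemize}
\item[\rm(a)] Let $S\subset\{\re s\ge-\alpha^2/8\}$ be compact and disjoint from $\Sigma(\alpha,k)$. Then eventually $-im+S$ lies in the resolvent set of $L_V$, and the resolvent is uniformly bounded there.
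\item[\rm(b)] If $s_*\in\Sigma(\alpha,k)$ and $\re s_*>0$, then $L_V$ has eigenvalues $-im+s$ with $s\to s_*$.
\end{itemize}
\end{proposition}

\begin{proof}
We pass to subsequences without further mention.

\emph{Step 1: weak limits.} Let $(\sigma-L_V)v=\PP f$, where $\sigma=-im+s$, $s\to s_\infty$, and $\|v\|\le C$. Assume that
\begin{equation}\label{force}
\|f-r^{-1}e^{im\theta}G(\theta,y)(e_\theta-ie_r)\|\to0
\end{equation}
for a fixed $G\in C_0^\infty(\T\times(0,\infty))$, possibly zero. By \eqref{energy}, $\delta\|\nabla v\|\le C$. By \eqref{VW} we may then replace $L_V$ by $L_W$ without affecting \eqref{force}.

Write $v=\nabla^\perp(\delta\varphi)$, with $\varphi=\varphi_y=0$ at $y=0$. Then $\|\zeta\|\le C$ and
\[
\|v\|^2=\iint\big(|\varphi_y|^2+\delta^2|\varphi_\theta|^2\big)\,d\theta\,dy .
\]
Moreover, $\varphi$ is bounded in $L^2(\T;W^{2,2}(0,Y))$ for each $Y$. Hence $e^{-im\theta}\varphi$ and $\tilde\zeta:=e^{-im\theta}\zeta$ have local weak limits $\varphi_\infty\in L^2(\T;W_0^{2,2}(0,\infty))$ and $\zeta_\infty=(\partial_y^2-\alpha^2)\varphi_\infty$.

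After conjugation by $e^{im\theta}$, the operator $\delta\partial_\theta$ tends to $i\alpha$ on test functions, and $r^2\sigma+\partial_\theta$ tends to $s_\infty-2i\alpha y+\partial_\theta$. Also $m\delta R\to k$. By Lemma \ref{approx}, the limit of \eqref{vort} is
\[
(s_\infty+\partial_\theta-\partial_y^2+\alpha^2-2i\alpha y)\zeta_\infty+ik\big((U-2\sin\theta)\zeta_\infty-U''\varphi_\infty\big)=(\partial_y-\alpha)G .
\]
We may cancel $\partial_y-\alpha$, whose kernel grows exponentially. With $\Theta(t):=e^{s_\infty t+2ik\cos t}$, the function $u:=\Theta\,(\varphi_\infty'+\alpha\varphi_\infty)$ thus solves
\begin{equation}\label{limit}
u_t=(A_\alpha-ikB_\alpha)u+\Theta G,\qquad u(t+2\pi)=e^{2\pi s_\infty}u(t).
\end{equation}
It belongs to $L^2_{\rm loc}(\R;W_0^{1,2})$. A cut-off at large $y$ justifies the energy identity in this class, so $u$ is given by the propagator of \eqref{ueq} and Duhamel's formula.

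Suppose now that (a) fails. By Lemma \ref{spec} there is a sequence as above with $\|v\|=1$, $G=0$ and $s_\infty\in S$. Then $u=0$, so $\tilde\zeta\rightharpoonup0$. Testing \eqref{lamb} with $\delta v$ and taking imaginary parts, we get
\begin{equation}\label{contra}
\alpha\le|\langle\zeta W^\perp,v\rangle|+o(1).
\end{equation}
The next two steps show that the right-hand side tends to zero.

\emph{Step 2: the region $y\ge2Y$.} Let $\chi(y)$ vanish for $y\le Y$ and equal $1$ for $y\ge2Y$, with $|\chi'|\le C/Y$. By \eqref{W2},
\[
\delta|\nabla\chi|\le C/Y,\qquad|W\cdot\nabla\chi|\le C\delta,\qquad\delta|\nabla\varpi|\le Ce^{-2y/3}.
\]
Test the equation $(\sigma+W\cdot\nabla-\delta^2\Delta)\zeta=\delta\curl f-\delta v\cdot\nabla\varpi$ with $\chi^2\zeta$. For $\eta:=\chi\zeta$ this gives
\[
\sigma\|\eta\|^2+\langle W\cdot\nabla\eta,\eta\rangle+\delta^2\|\nabla\eta\|^2=O\big(Y^{-1}+o(1)\big)\big(1+\delta\|\nabla\eta\|\big).
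\]
The second term is purely imaginary, so the real part shows that $\delta\|\nabla\eta\|\le C$. The imaginary part, multiplied by $\delta$, and the bound $|W|\le2$ then give $\alpha^2\|\eta\|^2\le4\delta^2\|\nabla\eta\|^2+o(1)$. Insert this in the real part and use $\re s\ge-\alpha^2/8$. The result is $\limsup\|\eta\|^2\le C/Y$. The region $y\ge2Y$ therefore contributes at most $CY^{-1/2}+o(1)$ to \eqref{contra}.

\emph{Step 3: the layer.} By Poincar\'e's inequality and $\delta\|\nabla v\|\le C$, the region $y\le1/Y$ contributes at most $C/Y$. Now let $\chi\in C_0^\infty(0,\infty)$. By \eqref{vort},
\[
\big(\partial_\theta-\delta^2(\partial_\theta+im)^2\big)(\chi\tilde\zeta)=h^0+\delta(\partial_\theta+im)h^1,
\]
with $h^0,h^1$ bounded in $L^2(\T;W^{-2,2})$. The Fourier coefficients with $n\ne0$ thus satisfy
\[
\|\chi\tilde\zeta_n\|_{W^{-2,2}}\le C|n|^{-1/2}\big(\|h^0_n\|_{W^{-2,2}}+\|h^1_n\|_{W^{-2,2}}\big).
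\]
Each fixed coefficient tends to zero in $W^{-2,2}$ by Rellich's theorem. Hence $\chi\zeta\to0$ in $L^2(\T;W^{-2,2})$ and, by interpolation with $L^2$, in $L^2(\T;W^{-1,2})$. Near the support of $\chi$, the function $r^2W^\perp\cdot v$ is bounded in $L^2(\T;W^{1,2})$. So $\langle\chi\zeta W^\perp,v\rangle\to0$. As $Y$ is arbitrary, \eqref{contra} is contradicted, and (a) is proved.

\emph{Step 4: proof of {\rm(b)}.} If (b) fails, there is a small closed disk $D'$ about $s_*$, with $\partial D'\cap\Sigma(\alpha,k)=\emptyset$, such that $-im+D'$ lies in the resolvent set along a subsequence. By (a) and the maximum principle, the resolvent at $-im+s_*$ is uniformly bounded. Step 1 then solves \eqref{limit}, with $s_\infty=s_*$, for \emph{every} $G$. The Duhamel integrals over $[0,2\pi]$ of the sources $\Theta G$ are dense in $L^2$. So $e^{2\pi s_*}-\M(\alpha,-ik)$ has dense range. This is impossible, because that operator is Fredholm of index $0$ and has a non-trivial kernel.
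\end{proof}

\section{Bifurcating Time-Periodic Solutions}
We do not know whether the critical eigenvalues are simple. We therefore use the topological form of Hopf's theorem, due to Chow, Mallet-Paret \& Yorke \cite{CMY} and Ize \cite{Iz}; see also \cite{IV}.

\begin{lemma}\label{ize}
Let $e^{i\vartheta}\in S^1$ act on $\bigoplus_{j=1}^J\mathbb C^{d_j}$ as multiplication by $e^{ij\vartheta}$ on the $j$-th summand. Let $f(\cdot,p)$ be an equivariant map of this space, defined and continuous near $(0,p_0)$, $p_0\in\R^2$, with
\[
f(z,p)=\textstyle\bigoplus_jT_j(p)z_j+o(|z|)
\]
uniformly in $p$. Suppose that the matrices $T_j(p)$ are continuous, and invertible for $p\ne p_0$, and that $\det T_1$ has non-zero winding number around $p_0$. Then $f$ has zeros with $z\ne0$ arbitrarily close to $(0,p_0)$.
\end{lemma}

Our main result is the following.

\begin{theorem}\label{main}
There are numbers $\e_0>0$, $0<a_1<a_2$, $0<k_1<k_2$ and $\beta\in\R$ such that the following holds for every $\e\in(0,\e_0)$.
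\begin{itemize}
\item[\rm(a)] {\rm Steady flow.} Problem \eqref{NS} has an analytic branch of steady solutions $V(\lambda)\in\e e_1+X^{2,q}$, $\lambda\in[a_1/\e,a_2/\e]$. Along it, $L_{V(\lambda)}:X_0^{2,q}\to H_q$ is an isomorphism.
\item[\rm(b)] {\rm Crossing.} For each integer $m\in[k_1/\e,k_2/\e]$ there are $\lambda_m\in(a_1/\e,a_2/\e)$ and $\omega_m>0$, with $|\omega_m-m-\beta|<1/2$, such that $\pm i\omega_m$ are eigenvalues of $L_{V(\lambda_m)}$. As $\lambda$ passes $\lambda_m$, the net number of eigenvalues crossing the imaginary axis at $i\omega_m$ is not zero.
\item[\rm(c)] {\rm Bifurcation.} For each such $m$ there is a real analytic curve
\[
\xi\in(-1,1)\mapsto\big(\bar v(\xi),w(\xi),\omega(\xi),\lambda(\xi)\big)\in X_0^{2,q}\times\mathscr W\times\R_+^2,
\]
equal to $(0,0,\omega_m,\lambda_m)$ at $\xi=0$ and with $w(\xi)\ne0$ for $\xi\ne0$, such that
\[
V(\lambda(\xi))(x)+\bar v(\xi)(x)+w(\xi)(x,\omega(\xi)t)
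\]
solves \eqref{NS} with $\lambda=\lambda(\xi)$. For $\xi\ne0$ this solution is time-periodic and not stationary.
\end{itemize}
\end{theorem}

\begin{proof}
Take $\alpha_0$, $k_0$ and $s_0=:-i\beta$ from Proposition \ref{select}. Set $a_1:=(k_0/(5\alpha_0))^2$ and $a_2:=(5k_0/\alpha_0)^2$. Part (a) is Proposition \ref{steady} for $R^2=\e\lambda\in[a_1,a_2]$.

By Lemma \ref{spec} we can fix $J$, independent of $\e$, such that for these $\lambda$ the operator $L_{V(\lambda)}$ has no eigenvalue $\pm ij\omega$ with $j>J$ and $\omega\ge k_0/(4\e)$. With this $J$, take $I$, $\mathcal K=:[k_1,k_2]$, $D$, $\alpha_s$ and $\alpha_u$ from Proposition \ref{select}. Given $m$ with $m\e\in\mathcal K$, parametrize the branch by
\[
\alpha=m\delta\in I,\qquad\text{that is,}\qquad\lambda=\e m^2/\alpha^2\in(a_1/\e,a_2/\e).
\]
Put $D_j:=j(-im+D)$. Apply Proposition \ref{conv} to the integers $jm$, $1\le j\le J$, and use the compactness of $I\times\mathcal K$. For all small $\e$, uniformly in $m$, we obtain:
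\begin{itemize}
\item[(1)] $\partial D_j$ lies in the resolvent set of $L_V$ for every $\alpha\in I$;
\item[(2)] at $\alpha=\alpha_s$, all eigenvalues in $D_j$ have negative real part;
\item[(3)] at $\alpha=\alpha_u$, some eigenvalue in $D_1$ has positive real part.
\end{itemize}
By (1) and Lemma \ref{spec}, the eigenvalues in $D_j$, counted with multiplicity, are the roots of a monic polynomial $p_j(\sigma,\alpha)$ with analytic coefficients. By (2) and Lemma \ref{res}, there are only finitely many $\alpha\in I$ at which some $p_j$ has a purely imaginary root. Between these values the number of roots of $p_1$ in $\re\sigma>0$ is constant. By (2) and (3) it must jump at one of them, say $\alpha_*$, interior to $I$. The net crossing is then non-zero at one of the purely imaginary roots $-i\omega_m\in D_1$ of $p_1(\cdot,\alpha_*)$. Since $L_V$ is real, this proves (b), with $\lambda_m:=\e m^2/\alpha_*^2$.

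To prove (c) we use the splitting of \cite{Ga}. Let $\tau:=\omega t$, and denote by a bar the average in $\tau$. The field $V(\lambda)+\bar v+w$, with $(\bar v,w)\in X_0^{2,q}\times\mathscr W$, solves \eqref{NS} if
\begin{equation}\label{split}
\begin{aligned}
L_{V(\lambda)}\bar v&=\PP\big(\bar v\cdot\nabla\bar v+\overline{w\cdot\nabla w}\big)&&\text{in }H_q,\\
(\omega\partial_\tau-L_{V(\lambda)})w&=-\PP\big(\bar v\cdot\nabla w+w\cdot\nabla\bar v+w\cdot\nabla w-\overline{w\cdot\nabla w}\big)&&\text{in }\mathscr H .
\end{aligned}
\end{equation}
By (K3) this system is analytic in $(\bar v,w,\omega,\lambda)$, and it commutes with shifts in $\tau$. By (a), the first equation determines $\bar v=O(\|w\|_{\mathscr W}^2)$ as an analytic function of $(w,\lambda)$ near $(0,\lambda_m)$.

Let $\mathscr W_1$ be the finite-dimensional space of sums $\sum_{j=1}^J\re(z_je^{-ij\tau})$, where $z_j$ lies in the generalized eigenspace of $L_{V(\lambda_m)}$ at $-ij\omega_m$. The spectral projections give shift-invariant complements of $\mathscr W_1$ in $\mathscr W$ and in $\mathscr H$. Between these complements, $\omega_m\partial_\tau-L_{V(\lambda_m)}$ is injective, by Fourier expansion and the choice of $J$. By (K2) it is invertible there. The Lyapunov--Schmidt method thus reduces \eqref{split} to an analytic, equivariant equation $f(z,\omega,\lambda)=0$ on $\mathscr W_1$.

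The $j$-th block $T_j$ of its linear part is the Schur complement of $-ij\omega-L_{V(\lambda)}$. Near $(\omega_m,\lambda_m)$, $\det T_j$ therefore equals $p_j(-ij\omega,\alpha)$ times a continuous, non-vanishing factor. By the finiteness shown above, all $T_j$ are invertible in a punctured neighborhood of this point. By the argument principle, the winding number of $\det T_1$ around it is, up to sign, the net crossing number, which is not zero.

Lemma \ref{ize} shows that $(0,\omega_m,\lambda_m)$ lies in the closure of the semianalytic set $\{f=0,\ z\ne0\}$. The curve selection lemma \cite{Lo} gives an analytic curve through that point which lies in this set for small $\xi>0$. By analyticity it does so for all small $\xi\ne0$. Rescaling $\xi$ completes the proof.
\end{proof}

\begin{remark}
The frequencies $\omega_m$ are distinct, so there are at least $(k_2-k_1)/\e-1$ bifurcation points $(\omega_m,\lambda_m)$. Unless $\lambda(\xi)$ is constant, analyticity shows that each half of a bifurcating curve lies, near $\xi=0$, strictly on one side of $\lambda_m$. The proof does not determine that side, nor the stability of the periodic flows. The constants $\e_0$, $a_1$, $a_2$ are not explicit.
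\end{remark}

\end{document}
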